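\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,slashed,fullpage}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sn}{\slashed\nabla}
\newcommand{\sD}{\slashed D}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Final State of Large Charged Scalar Fields on\\ Schwarzschild and Reissner--Nordstr\"om Black Holes}
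\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every smooth solution of the massless Maxwell-Klein-Gordon system with finite, slightly weighted energy on the exterior of a Schwarzschild or subextremal Reissner--Nordstr\"om black hole converges in local energy to a single Coulomb field. There is no restriction on size, charge or symmetry. The main step is to show that the limits of time translates of a solution are real analytic, in spite of the trapped null geodesics and the long range field at infinity. Unique continuation from the horizon then forces these limits to be stationary.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{The Maxwell-Klein-Gordon System}
Let $D=\nabla+iA$ be a unitary connection on a Hermitian line bundle over a Lorentzian manifold, let $F=dA$, and let $\phi$ be a section. The massless Maxwell-Klein-Gordon system is
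\begin{equation}\label{MKG}
D^\alpha D_\alpha\phi=0,\qquad \nabla^\beta F_{\alpha\beta}=\Im(\phi\overline{D_\alpha\phi}).
\end{equation}
In Minkowski space, global existence is due to Eardley and Moncrief \cite{EM}, and at finite energy to Klainerman and Machedon \cite{KM}. Decay in the presence of charge was proved by Lindblad and Sterbenz \cite{LS} for small data and by Yang and Yu \cite{YY} for large data. Kauffman \cite{K} treated small data on metrics close to Minkowski space whose light cones approach those of Schwarzschild, and Kauffman and Lindblad \cite{KL} coupled the system to Einstein's equations. These spacetimes have neither a horizon nor trapped null geodesics.

Outside a black hole one expects the scalar field to disperse or fall in, leaving a Coulomb field. For the linear Maxwell equations see Blue \cite{B} and Sterbenz and Tataru \cite{ST}, and for the linear charged wave equation see Gajic \cite{G}. For \eqref{MKG}, Van de Moortel \cite{VdM} proved decay of weakly charged, spherically symmetric solutions, and the preprint \cite{GMA} addresses small data without symmetry. We know of no result for large data without symmetry.

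One obstruction is that the large data theory in Minkowski space rests on monotonicity formulas and conformal compactification. At the photon sphere the Morawetz identity for \eqref{MKG} has a term of the wrong sign, and the usual correction for it produces a cubic term with no sign. In addition, the field can extract energy by discharging the black hole, so the final charge is not known in advance.

\subsection{The Background Spacetime}
We fix $|\mathsf e|<M$ and take the exterior region of
\[
g=-\Omega^2dt^2+\Omega^{-2}dr^2+r^2d\omega^2,\qquad \Omega^2=1-\tfrac{2M}{r}+\tfrac{\mathsf e^2}{r^2}.
\]
The case $\mathsf e=0$ is Schwarzschild, and $\mathsf e$ is unrelated to the charge of $F$. Let $x\in\R$ be the tortoise coordinate, $dx=\Omega^{-2}dr$, with $x=0$ at the photon sphere. We set
\[
V=\frac{\Omega^2}{r^2},\qquad W=\frac{2M}r-\frac{2\mathsf e^2}{r^2}>0,\qquad h=dx^2+V^{-1}d\omega^2,
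\]
so that $g=\Omega^2(-dt^2+h)$. The only critical point of $V$ is a nondegenerate maximum at $x=0$. As $x\to-\infty$ we have $V\approx e^{2\kappa x}$, where $\kappa>0$ is the surface gravity, and $W'/W\to0$. As $x\to+\infty$ we have $V\sim x^{-2}$ and $W'<0$.

\subsection{The Main Theorem}
Capital indices and slashed derivatives refer to the unit sphere. We define $\psi=r\phi$, $\rho=V^{-1}F_{tx}$, $\sigma=F_{12}$, and
\begin{gather*}
\mathcal K=\int_{S^2}|D_t\psi|^2+|D_x\psi|^2+|F_{t\cdot}|^2+|F_{x\cdot}|^2,\qquad
\mathcal U=\int_{S^2}|\sD\psi|^2+W|\psi|^2+\rho^2+\sigma^2,\\
e=\mathcal K+V\mathcal U,\qquad j=-2\int_{S^2}\Re(D_t\psi\overline{D_x\psi})+F_{tA}F_{xA},
\end{gather*}
where $F_{t\cdot}=(F_{tA})$ and $F_{x\cdot}=(F_{xA})$. The conserved energy is $\int e\,dx$. The spherical mean $\sigma_0$ of $\sigma$ is a constant fixed by the bundle, and is zero for the trivial bundle. The \emph{Coulomb field} $F^q$ is given by $\rho=q$, $\sigma=\sigma_0$, $F_{t\cdot}=F_{x\cdot}=0$.

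\begin{Theorem}\label{Main}
Take smooth initial data for \eqref{MKG} on $\{t=0\}$ which satisfy the Gauss constraint and, for some $p>0$,
\begin{equation}\label{data}
\int_\R\la x\ra^p\,e(0,x)\,dx<\infty .
\end{equation}
Then the solution is smooth on the whole exterior, and there is $q\in\R$ such that for every $X$
\begin{equation}\label{conv}
\lim_{t\to\infty}\int_{|x|\le X}\int_{S^2}\Big(|\phi|^2+|D\phi|^2+|F-F^q|^2\Big)(t,x,\omega)\,d\omega\,dx=0 .
\end{equation}
\end{Theorem}

\begin{Remark}
In particular there is no stationary, periodic or recurrent scalar hair in this class, and no energy remains at the photon sphere by moving to ever higher frequencies. The proof uses compactness and gives no rate. The metric is fixed, and extremal and rotating black holes are not covered.
\end{Remark}

The proof is organized as follows. Section 2 contains the multiplier identities, and shows that at late times little energy is found at a large fixed distance from the photon sphere. In Section 3 we prove, from the energy bound alone, that each high frequency part of the solution obeys a linear covariant wave equation up to an error which gains a power of the frequency. Section 4 treats this equation at the photon sphere and deduces that the time translates of the solution are precompact. We show in Sections 5 and 6 that their limits are smooth and then analytic, and in Section 7 that they are stationary. Section 8 identifies the limit. The appendix contains a null form estimate and the proof of global existence.

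The scheme of compactness, analyticity and unique continuation comes from the theory of damped semilinear waves; see Dehman, Lebeau and Zuazua \cite{DLZ}, Hale and Raugel \cite{HR}, and Joly and Laurent \cite{JL,JL2}, the last of which allows trapping. Here there is no damping, the nonlinearity contains derivatives, and the interaction has long range. The commutator fields in Section 4 are those of Holzegel and Kauffman \cite{HK}, and the use of a pair of them is related to Dyatlov \cite{Dy}. Lemma \ref{incoming} is a variant of the $r^p$ estimate of \cite{DR}. The coupling of Carleman and transport estimates in Section 7 follows Ionescu and Klainerman \cite{IK}.

\section{Notation and Preliminary Identities}
\subsection{General Notation}
Implicit constants may depend on the solution and on fixed parameters. The letter $\e$ denotes an arbitrarily small positive number, which may change from line to line. Integrals and the pairing $\la\cdot,\cdot\ra$ use $dt\,dx\,d\omega$. Spacetime tensors are measured with $dt^2+h$. For a unitary connection $\nabla$ on a Hermitian bundle, with curvature $\cR$, we write
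\[
\cP=-\nabla_t^2+\nabla_x^2+V\sn^2,\qquad |\nabla w|^2=|\nabla_tw|^2+|\nabla_xw|^2+V|\sn w|^2 .
\]
Fix a smooth nondecreasing function $\ell(x)$, equal to $1$ for $x\le0$ and to $x$ for $x\ge2$. Then $|V'/V|\approx|\tanh x|/\ell$, and $h$ has bounded geometry at the scale $\ell$. A \emph{block} is a set
\[
\fB(t_0,x_0)=\{|t-t_0|+|x-x_0|\le\ell(x_0)/10\}\times S^2 .
\]

\subsection{The Equations}
With $J=\Im(\psi\overline{D\psi})$, the system \eqref{MKG} and $dF=0$ become $\cP\psi=VW\psi$ and
\begin{subequations}\label{Max}
\begin{gather}
\partial_x\rho=J_t-\dv F_{t\cdot},\quad \partial_t\rho=J_x-\dv F_{x\cdot},\quad
\partial_t\sigma=\curl F_{t\cdot},\quad\partial_x\sigma=\curl F_{x\cdot},\label{Max1}\\
\partial_tF_{tA}-\partial_xF_{xA}=V(J_A-\epsilon_{AB}\sn_B\sigma),\qquad
\partial_tF_{xA}-\partial_xF_{tA}=-V\sn_A\rho .\label{Max2}
\end{gather}
\end{subequations}
These imply the Fackerell--Ipser equations
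\begin{equation}\label{FI}
\cP\rho=-(dJ)_{tx},\qquad\cP\sigma=-V(dJ)_{12},\qquad dJ=\Im(D\psi\wedge\overline{D\psi})-|\psi|^2F .
\end{equation}
With respect to $-dt^2+h$, the current of $F$ is $VJ$. Conservation of the total energy-momentum tensor gives
\begin{equation}\label{cons}
\partial_te+\partial_xj=0,\qquad
\partial_tj+\partial_x(\mathcal K-V\mathcal U)=-V'\mathcal U-VW'\int_{S^2}|\psi|^2,\qquad |j|\le\mathcal K .
\end{equation}

\subsection{Weighted Energy Estimates}
Here we consider a global smooth solution satisfying \eqref{data}, and assume as we may that $p<1$. Let $\varsigma_0$ be smooth, with $|\varsigma_0|\le1$ and $\varsigma_0=\sgn x$ for $|x|\ge1$.

\begin{Lemma}\label{incoming}
We have $\sup_{t\ge0}\int\la x\ra^p(e-j\sgn x)\,dx<\infty$.
\end{Lemma}
\begin{proof}
Fix $1<b<2-p$ and $t_0\geq0$, and let $f=\la x\ra^p\big(1+(t-t_0)^2/(L\la x\ra)^2\big)^{-b/2}$. Differentiate $\int f(e-\varsigma_0j)\,dx$ using \eqref{cons}. For $|x|\ge1$ the resulting integrand is
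\[
f_t(e-\varsigma_0j)-|f_x|(\mathcal K-\varsigma_0j)-\big(f|V'/V|-|f_x|\big)V\mathcal U+\varsigma_0fVW'\textstyle\int_{S^2}|\psi|^2 .
\]
For large $|x|$ the ratio $|xf_x|/f$ lies between $p-o(1)$ and $p+b<2$, while $|f_t|\les f/(L\la x\ra)$. So the integrand is nonpositive when $|x|$ and $L$ are large. The remaining region contributes $O(\la t-t_0\ra^{-b})$. Now integrate from $0$ to $t_0$.
\end{proof}

Next fix $0<\gamma<1$ and $1<b<2-\gamma$. Let $\varpi=(V\ell)^{-\gamma}(1+t^2/(L\ell)^2)^{-b/2}$, and for large $K$ define
\begin{equation}\label{Phi}
f_K=\varsigma_0\min(\varpi,K),\qquad\Phi(t;t_1)=\int f_K(t-t_1,x)\,j(t,x)\,dx .
\end{equation}

\begin{Lemma}\label{tight}
For $L$ large and $t_2\ge t_1$ we have $\Phi(t_2;t_1)\ge\Phi(t_1;t_1)-C$, with $C$ independent of $K$. Moreover, uniformly in $x_0$,
\begin{equation}\label{blockdecay}
\limsup_{t_0\to\infty}\int_{\fB(t_0,x_0)}|D\psi|^2+VW|\psi|^2+V^{-1}|F|^2\les\ell\,(V\ell)^\gamma\big|_{x=x_0}.
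\end{equation}
\end{Lemma}
\begin{proof}
With $f=f_K(\cdot-t_1)$, the integrand of $\partial_t\Phi$ is
$f_tj+f_x\mathcal K-(fV)_x\mathcal U-fVW'\int_{S^2}|\psi|^2$.
For large $|x|$ it is nonnegative where $\varpi>K$. Where $\varpi<K$, we have $\ell^{-1}\les f_x/|f|\le(1-c)|V'/V|$ and $|f_t|\les|f|/(L\ell)$. Hence, with $\varpi$ evaluated at $t-t_1$,
\begin{equation}\label{dPhi}
\partial_t\Phi(t;t_1)\ge c\int_{\{\varpi<K\}}\ell^{-1}\varpi\,e\,dx-C\la t-t_1\ra^{-b}.
\end{equation}
This proves the first claim. It also shows that the bounded function $\Phi(t;0)$ has a limit $\Phi_\infty$. The function $\Phi(t;t_0)$ has the same limit, because $f_K(t-t_0,\cdot)-f_K(t,\cdot)\to0$ uniformly. Since $f_K$ is even in $t$, we also have $\Phi(t_0/2;t_0)=\Phi(t_0/2;0)$. Thus the integral of $\partial_t\Phi(t;t_0)$ over $[t_0/2,\infty)$ tends to zero as $t_0\to\infty$. Integrating \eqref{dPhi}, with $K$ so large that $\varpi<K$ on the block, gives \eqref{blockdecay}.
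\end{proof}

\subsection{A Linear Morawetz Inequality}
For a compactly supported section $w$ and real functions $\theta(t)$, $f(t,x)$, $k(t,x)$, integration by parts gives
\begin{subequations}\label{ids}
\begin{align}
\int\theta'|\nabla w|^2&=2\Re\la\cP w,\theta\nabla_tw\ra+O\Big(\int|\theta\cR||w||\nabla w|\Big),\label{idE}\\
\int2f_x|\nabla_xw|^2-fV'|\sn w|^2-2f_t\Re(\nabla_tw\cdot\overline{\nabla_xw})&=-\Re\la\cP w,2f\nabla_xw+f_xw\ra\nonumber\\
&\quad+O\Big(\int|\partial^3f||w|^2+|f\cR||w||\nabla w|\Big),\label{idM}\\
\int k\big(|\nabla_tw|^2-|\nabla_xw|^2-V|\sn w|^2\big)&=\Re\la\cP w,kw\ra+O\Big(\int|\partial^2k||w|^2\Big).\label{idL}
\end{align}
\end{subequations}

\begin{Lemma}\label{Mor}
Let $0<\gamma<1$, $n\ge0$ and $\varpi=V^{-\gamma}\ell^n\big(1+(t-t_0)^2/(L\ell)^2\big)^{-1}$ with $L$ large. Let $\zeta$ be either $\tanh x$, or a nondecreasing function which vanishes for $|x|\le\frac14$ and satisfies $|\zeta^{(i)}|\les\ell^{-i}$. Then
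\begin{multline*}
\int\varpi\Big(\zeta'|\nabla_xw|^2+\ell^{-1}\zeta\tanh x\,|\nabla w|^2\Big)\\
\les\int\varpi\Big(\ell^{-3}|w|^2+|\zeta\cR||w||\nabla w|\Big)+\big|\la\cP w,2\zeta\varpi\nabla_xw+f_1w\ra\big|,
\end{multline*}
where $|\partial^if_1|\les\varpi\ell^{-1-i}$ and all integrals are over the support of $\zeta$.
\end{Lemma}
\begin{proof}
Take $f=\zeta\varpi$ and $k=-fV'/V\approx\varpi\ell^{-1}\zeta\tanh x$. Since $\ell$ is constant for $x\le0$, we have $f_x\ge\zeta'\varpi+\gamma k$. Also $f_t^2\les L^{-2}kf_x$. Add $\gamma/2$ times \eqref{idL} to \eqref{idM}.
\end{proof}

\section{Local Estimates at the Energy Level}
\subsection{Cells and Gauges}
Given a point $(t_0,x_0,\omega_0)$ and a size $l\le c_0\ell(x_0)$, with $c_0$ small, let $y^0=(t-t_0)/l$ and $y^1=(x-x_0)/l$. Let $y^2,y^3$ be normal coordinates at $\omega_0$ divided by $lV(x_0)^{1/2}$. We call $Q=\{|y|<1\}$ a \emph{cell}, and write $nQ=\{|y|<n\}$. In a cell we use the $y$ components of $F$, we replace $h$ by $l^{-2}h$, and we replace $\psi$ by $lV(x_0)^{1/2}\psi$. The equations then have uniformly smooth coefficients, independent of $y^0$. The spacetime integral of the energy density is unchanged up to a bounded factor.

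Let $B_Q$ be the supremum over time slices of $5Q$ of the $L^2$ norm of $(\psi,D\psi,F)$. For smooth solutions the local energy inequality gives
\begin{equation}\label{BQ}
B_Q\les\|(\psi,D\psi,F)\|_{L^2(10Q)} .
\end{equation}
A \emph{grid} is a cover of a region by cells such that the sets $10Q$ have bounded overlap, and have comparable sizes when they meet. We fix a partition of unity $\eta_Q$ supported in $2Q$.

We use three conventions. Norms in a cell are taken after multiplying by a cutoff $\chi$, equal to $1$ on $3Q$, whose support shrinks slightly at each use. The right side of an estimate includes the boundedly many neighbouring cells. The symbol $\les_B$ allows a constant which is polynomial in $B_Q$.

On $5Q$ we choose the trivialization in which the potential $a$ has least $L^2$ norm for the \emph{Riemannian} metric $(dy^0)^2+h$. Then
\[
\partial_0a_0+\dv_ha=0,\qquad\|a\|_{H^1}\les\|F\|_{L^2}.
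\]
Two such potentials differ by a harmonic form, so the transition functions are $O_B(1)$ in every $C^k$. Write $\Psi^m$ for any pseudodifferential operator of order $m$ on $\R^4$. By ellipticity, $a=\Psi^{-1}F+\Psi^{-\infty}a$. The Gauss law says that $(\partial_0^2+\Delta_h)a_0$ is a smooth multiple of $J_0$. So the Lorentzian divergence $\fd=-2\partial_0a_0$ of $a$ satisfies $\fd=\Psi^{-1}J+\Psi^{-\infty}a$. Up to smooth factors and linear first order terms, $\Box a=d\fd-J$. Thus $u=(a,\psi)$ satisfies
\begin{equation}\label{schem}
\Box u=\Psi^0(u\,\partial u+u^2+u^3)+\Psi^1u .
\end{equation}
Here $\Box=-\partial_0^2+h^{ij}\partial_i\partial_j$, with $h$ extended to be Euclidean outside a compact set. Apart from \eqref{BQ}, this section applies equally to $H^1$ solutions in these gauges with $B_Q<\infty$.

\subsection{Strichartz Bounds}
Let $u_\lambda$, for dyadic $\lambda\ge1$, be the Littlewood--Paley pieces of $u$ in $\R^4$. Mixed norms take time first. We define
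\[
\|u\|_{X^s}=\|u\|_{H^s}+\|\Box u\|_{H^{s-1}},\qquad c_Q(s)=\|(a,\psi)\|_{X^s}+\|\fd\|_{H^s}.
\]
Note that $\Psi^m$ maps $X^s$ to $X^{s-m}$, and that elements of $X^s$ are microlocally in $H^{s+1}$ off the characteristic set.

We use the Strichartz estimate for smooth coefficients \cite{Kap,MSS}: on time intervals of length at most one,
\[
\|u\|_{L^qL^p}\les\|(u,\partial u)\|_{L^\infty L^2}+\|\Box u\|_{L^1L^2},\qquad\tfrac1q+\tfrac3p=\tfrac12,\quad6\le p<\infty.
\]
On an interval $I$ of length $\tau$, the energy inequality bounds the right side by $\tau^{-1/2}\|u\|_{H^1(I)}+\tau^{1/2}\|\Box u\|_{L^2(I)}$. Following the time slicing idea of \cite{BC}, we square and sum over intervals of length $\tau=\|u_\lambda\|_{L^2}/\|u_\lambda\|_{X^0}$. With Bernstein's inequality this gives
\begin{equation}\label{Str}
\|u_\lambda\|_{L^\infty L^2}+\lambda^{-1-\e}\|u_\lambda\|_{L^2L^\infty}\les\|u_\lambda\|_{L^2}^{1/2}\|u_\lambda\|_{X^0}^{1/2}.
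\end{equation}

\begin{Lemma}\label{apriori}
We have $c_Q(1-\e)\les_BB_Q$, where the degree of the polynomial is independent of $\e$. For $s\ge1-\e$ and $0<\delta'\le1$,
\begin{gather}
\|u\,\partial u\|_{H^{s-1-\e}}+\|(u^2,u^3,\fd\psi)\|_{H^{s-1/2-\e}}\les_Bc_Q(s),\label{prod}\\
c_Q(s+\delta'/3)\les_Bc_Q(s)+\|\psi\|_{H^{s+\delta'}}+\|F\|_{H^{s-1+\delta'}}.\label{upgrade}
\end{gather}
\end{Lemma}
\begin{proof}
The formula for $a$ gives $\|a_\lambda\|_{L^\infty L^2}\les B_Q\lambda^{-1}$. By Kato's diamagnetic inequality $\psi\in L^\infty L^6$, so $\partial\psi=D\psi-ia\psi\in L^\infty L^2$. Hence
\begin{equation}\label{enbd}
\|u_\lambda\|_{L^\infty L^2}\les_BB_Q\lambda^{-1},
\end{equation}
and $u^2,u^3\in H^{-\e}$. Suppose that $u\in X^{1-2\beta}$, which holds for $\beta=\frac12$. Then \eqref{Str} gives $\|u_\lambda\|_{L^2L^\infty}\les\lambda^{\beta+\e}$. Estimating interactions of two high frequencies either in the same way as the others or by Bernstein's inequality, we get
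\[
\|(u\,\partial u)_\lambda\|_{L^2}\les\lambda^{\beta+\e}+\sum_{\mu\ge\lambda}\min(\mu^{\beta+\e},\lambda^{3/2}\mu^{-1})\les\lambda^{3\beta/2+\e}.
\]
By \eqref{schem} we may replace $\beta$ by $3\beta/4+\e$, and finitely many steps prove the first claim. At each step the new norm is bounded by a fixed polynomial in $B_Q$ times the square root of the old one, plus a fixed polynomial. So the degree stays bounded.

Now suppose that
\begin{equation}\label{Ys}
\|u_\lambda\|_{L^2}+\|u_\lambda\|_{L^\infty L^2}+\lambda^{-1}\|u_\lambda\|_{L^2L^\infty}\les\lambda^{-s+\e},
\end{equation}
as follows from $u\in X^s$. In each product we use \eqref{Ys} for a factor of highest frequency. For the other factors we use \eqref{enbd}, $\|u_\mu\|_{L^2L^\infty}\les_B\mu^\e$ and $\|u_\mu\|_{L^\infty}+\|\fd_\mu\|_{L^2L^\infty}\les_B\mu^{1/2+\e}$. If $\fd$ has the highest frequency we put it in $L^2$. This gives \eqref{prod}. Finally, if $u\in X^s\cap H^{s+\delta'}$, then \eqref{Str} gives \eqref{Ys} with $s+\delta'/2$ in place of $s$. The same product estimates and \eqref{schem} give \eqref{upgrade}.
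\end{proof}

\subsection{The Null Structure}
Let $\cQ_{\mu\nu}(u,v)=\partial_\mu u\,\partial_\nu v-\partial_\nu u\,\partial_\mu v$. The form $\int\cQ(u_0,u_1)u_2\,dy$ is antisymmetric in its three arguments. The next estimate gains a power of the lowest frequency over \eqref{Str}. It is proved in the appendix.

\begin{Lemma}\label{null}
There is $\delta_0\in(0,\frac12)$ such that, if $u_0,u_1,u_2$ have dyadic frequencies whose least is $\lambda_0$ and whose greatest is $\lambda$, then
\[
\Big|\int\cQ(u_0,u_1)u_2\,dy\Big|\les\lambda_0^{2-\delta_0}\lambda\prod_i\|u_i\|_{X^0}.
\]
\end{Lemma}

With the flat Laplacian of $\R^4$, a vector field of nonzero frequency can be written as
\[
\alpha^i=\partial_kb^{ki}+\partial_i\Delta^{-1}(\partial\cdot\alpha),\qquad b^{ki}=\Delta^{-1}(\partial_k\alpha^i-\partial_i\alpha^k).
\]
In $\alpha\cdot\partial z$ the first part gives $\frac12\cQ_{ki}(b^{ki},z)$. We put the second part in $L^2L^\infty$ by Bernstein's inequality. So for all dyadic $\nu,\mu,\lambda$,
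\begin{equation}\label{null2}
\Big|\int\alpha_\nu\cdot\partial z_\mu\,v_\lambda\,dy\Big|\les\nu^{1-\delta_0}\big(\|\alpha_\nu\|_{X^0}+\|\partial\cdot\alpha_\nu\|_{L^2}\big)\,\mu\|z_\mu\|_{X^0}\|v_\lambda\|_{X^0}.
\end{equation}

\subsection{The High Frequency Equation}
Fix a grid and a frequency $N>0$, and consider the cells with $\lambda=Nl\ge1$. Let $\Pi$ be the Fourier multiplier $\beta(\xi_0/\lambda)\beta_0(\xi'/\lambda)$. Here $\beta\in C_0^\infty(\R\setminus0)$ equals $1$ for $\frac12\le|\xi_0|\le2$, and $\beta_0\in C_0^\infty$ equals $1$ on a ball so large that it has no effect near the characteristic set. In each cell we define, using a time independent orthonormal frame for two-forms,
\[
w^Q=\Big(\Pi(\chi\psi),\ \lambda^{-1}\Pi\big(\chi\,(V(x_0)/V)^{1/2}F\big)\Big).
\]
In the original units this is the part of $(\psi,N^{-1}V^{-1/2}F)$ with time frequency about $N$. We also split $\chi a=a_<+a_>$ at frequency $\lambda^{1/20}$. In the original units we set
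\[
w=w_N=\sum_Q\eta_Qw^Q,\qquad\nabla=\Big(D-i\sum_Q\eta_Qa^Q_>\Big)\oplus\nabla^{-dt^2+h}.
\]
In a cell we write $\nabla=\partial+\fa$, and $\cP$ is formed with this connection.

\begin{Proposition}\label{HF}
There is an absolute constant $\delta\in(0,\frac14)$ with the following property. Let $s\ge1-\e$ and $c=c_Q(s)\lambda^{1-s}$. On $2Q$ we have
\begin{subequations}
\begin{gather}
\|\fa\|_{C^k}\les_B\lambda^{(k+1/2)/20},\qquad\|\fa\|_{L^2L^\infty}\les_B\lambda^\e,\label{HFa}\\
\|w\|_{X^k}\les_Bc\lambda^{k-1}\quad(k\in\R),\qquad\|w-w^Q\|_{H^1}\les_Bc\lambda^{-1},\label{HFb}\\
\|\cP w\|_{L^2}\les_Bc\lambda^\e,\qquad|\la\cP w,\eta_Qv\ra|\les_Bc\lambda^{-\delta}\|v\|_{X^0}.\label{HFc}
\end{gather}
\end{subequations}
Up to rapidly decaying errors, $w$ and $\cP w$ have frequencies $|\xi_0|\approx|\xi|\approx\lambda$.
\end{Proposition}
\begin{proof}
The scalar part of $\fa$ is $i\sum_{Q'}\eta_{Q'}a^{Q'}_<$ plus derivatives of transition phases, and the other part is smooth. So \eqref{HFa} follows from \eqref{enbd} and Lemma \ref{apriori}. The frequency localization and the first bound in \eqref{HFb} follow from the smoothness of the transition functions. Near the characteristic set, the operators $\Pi$ of two overlapping cells have the same principal symbol $\beta(\xi_t/N)$. Their difference therefore gains a factor $\lambda^{-1}$ on $X^s$, which is the second bound in \eqref{HFb}.

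Let $\cP_0$ be the operator obtained by dropping the scalar part of $\fa$. Its coefficients are time independent, so the principal symbol of $[\cP_0,\Pi]$ vanishes near the characteristic set. This commutator therefore contributes $O_B(c\lambda^{-1})$ in $L^2$.

For the scalar field we have $(\cP_0+2ia\cdot\partial)\psi\in H^{s-1/2-\e}$ by \eqref{prod}. Moreover
\[
\Pi(a\cdot\partial\psi)-a\cdot\partial\Pi\psi=[\Pi,a_<\cdot\partial]\psi+\Pi(a_>\cdot\partial\psi)-a_>\cdot\partial\Pi\psi .
\]
The commutator is $O_B(c\lambda^{-7/8})$ in $L^2$. The vector field $\alpha$ dual to $a_>$ satisfies $\|\alpha\|_{X^s}+\|\partial\cdot\alpha\|_{H^s}\les c_Q(s)$, and is negligible at frequencies much less than $\lambda^{1/20}$. We pair the other two terms with $v$ and sum \eqref{null2}. For $a_>\cdot\partial\Pi\psi$ we use $\alpha\in X^{1-\e}$ and $\Pi\psi\in X^1$. For $\Pi(a_>\cdot\partial\psi)$ we put the input of higher frequency in $X^s$ and the other in $X^{1-\e}$. Both sums are $O_B(c\lambda^{-\delta_0/20+\e}\|v\|_{X^0})$. The terms $a^{Q'}_>\cdot\partial w^Q$, which arise in passing from $D$ to $\nabla$, are estimated in the same way in the coordinates of $Q'$. Terms of order zero are $O_B(c\lambda^{-7/8})$ in $L^2$.

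The Hodge wave operator of $-dt^2+h$ applied to $F$ is $\pm d(VJ)$. So, up to smooth factors, $\cP(V^{-1/2}F)$ is a sum of null forms $\cQ(\bar\psi,\psi)$ and of terms $\partial(a|\psi|^2)$, $J$ and $F$. A smooth factor can be moved inside the null form at the cost of a term $\psi\,\partial\psi$. By \eqref{prod}, all terms other than the null forms lie in $H^{s-3/2-\e}$. By Lemma \ref{null}, the pairing of a null form with $\lambda^{-1}\Pi^*v$ is
\[
\les_B\lambda^{-1}c_Q(s)\|v\|_{X^0}\Big(\sum_{\mu\le\lambda}\mu^{1-\delta_0+\e}\lambda^{1-s}+\sum_{\mu\ge\lambda}\lambda^{2-\delta_0}\mu^{\e-s}\Big)\les c\lambda^{-\delta_0+\e}\|v\|_{X^0}.
\]
Finally, $\cP w=\sum\eta_{Q'}\cP w^{Q'}+\sum[\cP,\eta_{Q'}](w^{Q'}-w^Q)$, and the last sum is $O_B(c\lambda^{-7/8})$ in $L^2$. This proves the second bound in \eqref{HFc} with $\delta=\delta_0/40$. The first follows from \eqref{HFa}, \eqref{HFb} and \eqref{Str}.
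\end{proof}

We record three consequences. First, suppose that $\theta$, $f$ and $lk$ have derivatives of order $i$ bounded by $C_iAl^{-i}$ on a cell. Since $\|\nabla w\|_{X^0}\les_Bc$, the contribution of that cell to the right sides of \eqref{ids} is
\begin{equation}\label{err}
O_B\big(Al^{-1}c_Q(s)^2\lambda^{2-2s-\delta}\big).
\end{equation}
Second, $\partial\psi=D\psi-ia\psi$ and \eqref{prod} give, with a first constant independent of $B_Q$,
\begin{equation}\label{sharp}
\|\nabla w\|_{L^2(Q)}\les\|\Pi\chi(D\psi,F)\|_{L^2}+O_B(B_Q\lambda^{-1/3}).
\end{equation}
Third, the $w_N$ with $N$ dyadic determine the solution near the characteristic set. So for $s\le s'\le s+\frac12$ and any fixed $C$,
\begin{equation}\label{recover}
\|\psi\|_{H^{s'}}^2+\|F\|_{H^{s'-1}}^2\les_Bc_Q(s)^2+\sum_{\lambda\ge C}\lambda^{2s'-2}\|\nabla w_N\|^2_{L^2}.
\end{equation}
In the same way, the high frequency tail of the left side is bounded by the tail of the sum, up to a term which tends to zero.

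\section{Compactness}
\subsection{The Estimate at the Photon Sphere}
\begin{Lemma}\label{trap}
Let $T=C\log N$ with $C$ large. Suppose the cells in $\{|x|\le5,\ |t-t_0|\le T+5\}$ have $l\approx1$ and $B_Q+c_Q(s)\les1$. Set $\hat w=N^{s-1}w_N$, and let $\mathcal O$ be the $L^2$ norm of $\nabla\hat w$ on $\{|t-t_0|\le T,\ 2\le|x|\le3\}$. Then
\[
\|\nabla\hat w\|_{L^2(|t-t_0|\le1,\,|x|\le1)}\les N^\e(N^{-\delta}+\mathcal O)^{1/4}.
\]
\end{Lemma}
\begin{proof}
Take $t_0=0$. Write $V=V(0)\cosh^{-2}\vartheta(x)$, where $\vartheta$ is smooth and $\vartheta'>0$. For this proof we modify $\vartheta$, and with it $V$, outside $|x|\le4$, keeping $\vartheta'>0$ and making $\vartheta'=1$ for $|x|\ge5$. We also pull back the bundle and connection by a map $\R\to[-4,4]$ in $x$ which is the identity for $|x|\le3$ and locally constant for $|x|\ge4$. By \eqref{HFa}, the components of $\cR$ and their first derivatives are $O(N^{1/8})$, and $\cR_{x\cdot}=0$ for $|x|\ge4$.

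We add a mass term, which prevents the growth of low frequencies:
\[
\cP'=\cP-N^{1/2}V,\qquad E[z](t)=\int|\nabla z|^2+N^{1/2}V|z|^2\,dx\,d\omega .
\]
The energy identity then gives $|\partial_tE[z]|\les N^{-1/8}E[z]+\|\cP'z(t)\|_{L^2}E[z]^{1/2}$.

\emph{Step 1: comparison with free solutions.} Let $z=\chi_1(x)\hat w$, where $\chi_1=1$ for $|x|\le2$ and $\chi_1=0$ for $|x|\ge3$. Write $z=z_\pm+r_\pm$, where $\cP'z_\pm=0$ and $z_\pm$ has the Cauchy data of $z$ at $t=\mp T$. We have
\[
\cP'r_\pm=\chi_1\cP\hat w+[\cP,\chi_1]\hat w-N^{1/2}Vz .
\]
By the first bound in \eqref{HFc}, the energies of $z$, $z_\pm$ and $r_\pm$ are $O(N^\e)$ for $|t|\le T$.

Extend $r_+$ by zero to $t<-T$. Pair its equation with $\theta\nabla_tr_+$, where $\theta(t)$ decreases from $1$ to $0$ on $[-3,3]$ and $\theta'\le-c$ on $[-2,2]$. The last two source terms contribute $O(N^\e(\mathcal O+N^{-1/2}))$. In the first, only frequencies of $r_+$ above $N^{1/2}$ matter, since $\cP\hat w$ has frequency $N$. On these frequencies the mass term is bounded in $L^2$ by the energy. So in each cell this part of $r_+$ is $O(N^\e)$ in $X^1$, by its equation and \eqref{HFa}. Also $\|\fa r_+\|_{H^1}\les N^\e$. The second bound in \eqref{HFc} therefore applies. Together with the time reversed argument, it gives
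\begin{equation}\label{rsmall}
\int_{-2}^2E[r_\pm]\,dt\les N^\e(N^{-\delta}+\mathcal O).
\end{equation}

\emph{Step 2: commutation.} Let $\cG_\pm=\cosh\vartheta\,\nabla_x\pm\sinh\vartheta\,\nabla_t$. For the trivial connection, a direct computation gives
\[
V[V^{-1}\cP',\cG_\pm]=\pm2\vartheta'\partial_t\cG_\pm+\vartheta'^2\cG_\pm+\vartheta''(\sinh\vartheta\,\partial_x\pm\cosh\vartheta\,\partial_t).
\]
Hence $y=\cG_+z_+$ solves
\[
-(\nabla_t+\vartheta')^2y+\nabla_x^2y+V\sn^2y-N^{1/2}Vy=S,\qquad\|S(t)\|_{L^2}\les N^{1/8}E[z_+]^{1/2},
\]
where $S$ contains the $\vartheta''$ term and the curvature terms. Let $\tilde E$ be $E[y]$ with $\nabla_t$ replaced by $\nabla_t+\vartheta'$. Multiply the equation by $(\nabla_t+\vartheta')y$. We have $\vartheta'\ge c$ and $V^{1/2}|y|\les|\nabla z_+|$, and $\vartheta''$ has compact support. So
\[
\partial_t\tilde E\le-2c\tilde E+CN^{1/8+\e}\tilde E^{1/2}.
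\]
Since $\tilde E(-T)$ is bounded by a fixed power of $N$, the choice of $T$ gives $\tilde E^{1/2}\les N^{1/8+\e}$ for $|t|\le2$. The same holds for $\cG_-z_-$.

\emph{Step 3: almost orthogonality.} Let $\eta$ be a cutoff supported in one cell and in $\{|t|,|x|<2\}$. Put $Z=\eta\nabla_tz$ and $Z_\pm=\eta\nabla_tz_\pm$. By Step 2, $(\partial_x\pm\tanh\vartheta\,\partial_t)Z_\pm=O(N^{1/8+\e})$ in $L^2$. So the Fourier transform of $Z_\pm$ in time is $e^{\mp i\tau\varphi(x)}G_\pm$, where $\varphi'=\tanh\vartheta$, $\|G_\pm\|_{L^2}\les N^\e$ and $\|\partial_xG_\pm\|_{L^2}\les N^{1/8+\e}$. As $\varphi''\ge c$ on the support, van der Corput's lemma gives
\[
\Big|\int e^{-2i\tau\varphi}G_+\cdot\overline{G_-}\,dx\Big|\les|\tau|^{-1/2}\int|\partial_x(G_+\cdot\overline{G_-})|\,dx .
\]
Thus the frequencies $|\tau|\approx N$ contribute $O(N^{-3/8+\e})$ to $\la Z_+,Z_-\ra$. The function $Z$ is concentrated at these frequencies, so
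\[
\|Z\|^2\les N^{-3/8+\e}+N^\e\big(\|Z-Z_+\|+\|Z-Z_-\|\big).
\]
We now use \eqref{rsmall}. The other derivatives of $\hat w$ are controlled by $\nabla_t\hat w$ because $|\xi_0|\approx|\xi|$.
\end{proof}

\subsection{Compactness of the Time Translates}
\begin{Proposition}\label{compact}
Consider a global smooth solution satisfying \eqref{data}. On any fixed cell, in the gauge of that cell, the forward time translates of $(a,\psi)$ are precompact in $H^1_{loc}$.
\end{Proposition}
\begin{proof}
Since transition functions are bounded in $C^\infty$, we may use a grid with $l=c_0$. By \eqref{recover}, it suffices to show for each $X$ that
\begin{equation}\label{summable}
\sum_{N\text{ dyadic}}\ \sup_{t_0\ge3}\|\nabla w_N\|^2_{L^2(|t-t_0|\le1,\,|x|\le X)}<\infty .
\end{equation}
Let $R=N^{\delta_1}$ with $\e\ll\delta_1\ll\delta$, and let $z$ be $w_N$ cut off smoothly to $|x|\les R^3$. The energy gives $\|\psi(t,x)\|_{L^2(S^2)}\les\la x\ra^{1/2}$. So by \eqref{BQ}, the sum of $B_Q^2$ over a unit time interval of this region is $O(R^C)$. By \eqref{sharp}, the integral of $|\nabla z|^2$ over a unit time interval is $O(1)$. By \eqref{err} with $s=1-\e$, the right sides of \eqref{ids} for $z$ are then $O(R^{-1})$, for all multipliers with bounded derivatives supported in a time interval of length $O(R^2)$. This includes the error from the cutoff, which is $O(R^{-3}R^2)$.

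Let $\varsigma=x/\la x\ra$, and define the nonnegative quantities
\[
\cM(t)=\int|\nabla z|^2+2\varsigma\Re(\nabla_tz\cdot\overline{\nabla_xz})\,dx\,d\omega,\qquad
\mathcal B(t)=\int2\varsigma'|\nabla_xz|^2-\varsigma V'|\sn z|^2\,dx\,d\omega .
\]
Identities \eqref{idE} and \eqref{idM}, with $f=\theta\varsigma$, give
\begin{equation}\label{mono}
\int\theta\mathcal B-\theta'\cM\,dt=O(R^{-1}).
\end{equation}
So $\cM$ is almost nonincreasing. Using also \eqref{idL}, we have on every time interval of length $O(R^2)$
\begin{equation}\label{led}
\int\la x\ra^{-3}\tanh^2x\,|\nabla z|^2\les1 .
\end{equation}

Suppose that $t_0\ge3R^2$. We claim that the average of $\cM$ over $[t_0-2R^2,t_0-R^2]$ is $O(N^{-\delta_2})$ for some $\delta_2>0$. The region $1\le|x|\le R^{1/2}$ contributes $O(R^{-1/2})$ by \eqref{led}. The region $|x|\le1$ contributes $O(N^\e R^{-1/2})$, by \eqref{led} and Lemma \ref{trap} averaged in time.

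For $|x|\ge R^{1/2}/2$, let $L_\pm=\partial_t+\sgn x\,\partial_x$. There the integrand of $\cM$ is
\[
\les|\nabla_{L_\pm}z|^2+V|\sn z|^2+R^{-1}|\nabla z|^2.
\]
The Lie derivative of $F$ along $L_\pm$ is $d(i_{L_\pm}F)$. So, as in \eqref{sharp}, $\nabla_{L_\pm}w$ is controlled by $D_{L_\pm}\psi$ and $i_{L_\pm}F$. These are in turn controlled by $e-j\sgn x$. By Lemma \ref{incoming}, the first term has average $O(R^{-p/2})$. By \eqref{idL}, the second may be replaced by $|\nabla_tz|^2-|\nabla_xz|^2$, so its average is $O(R^{-p/4})$. This proves the claim.

In \eqref{mono} we let $\theta$ increase to $1$ on this interval and decrease to $0$ near $t_0$. This gives $\int_{|t-t_0|\le1}\cM\les N^{-\delta_2}$.

If $t_0<3R^2$, we let $\theta$ increase on $[0,1]$ instead, and get the bound $R^{-1}+\int_0^1\cM\,dt$. This is summable in $N$ by \eqref{sharp}, Plancherel's theorem and the finiteness of the energy. Since $\cM$ controls $|\nabla w_N|^2$ on $|x|\le X$, \eqref{summable} follows.
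\end{proof}

\section{$L^\infty$ Estimates for Limit Solutions}
From now on we use a grid with $l=c_0\ell(x)$. Given $t_n\to\infty$, we may pass to a subsequence along which the translates by $t_n$ converge in $H^1_{loc}$ in each cell, and the transition functions converge smoothly. The limit solves \eqref{MKG} for all $t\in\R$, with the same $\sigma_0$. We call it a \emph{limit solution}. Until Section \ref{final}, $(\psi,F)$ denotes a limit solution.

By \eqref{blockdecay} and the local energy inequality, its energy on each time slice of a block is $O((V\ell)^{1-\e})$. Integrating $D_x\psi$ from $x=0$, and using \eqref{BQ} for the approximating sequence, we obtain
\begin{equation}\label{base}
\int_\fB|D\psi|^2+V^{-1}|F|^2\les\ell(V\ell)^{1-\e},\qquad\|\psi\|_{L^2(S^2)}\les\ell^\e,\qquad\sum_{Q\cap\fB\ne\emptyset}B_Q^2\les\ell^\e .
\end{equation}

\begin{Proposition}\label{smooth}
For all $s$ and $\e$, and uniformly over blocks, $\sum_{Q\cap\fB\neq\emptyset}c_Q(s)^2\les\ell^\e$.
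\end{Proposition}
\begin{proof}
This holds for $s<1$ by Lemma \ref{apriori}. Assume it for some $s\ge1-\e$. We claim that for $N\ell$ large,
\begin{equation}\label{gain}
\|\nabla w_N\|_{L^2(\fB)}\les\ell^\e(N\ell)^{1-s-\delta/20}.
\end{equation}
By \eqref{recover} and \eqref{upgrade}, this raises $s$ by a fixed amount, and so proves the proposition.

Let $\fB=\fB(t_0,x_0)$ and $\ell_0=\ell(x_0)$. If $x_0\ge\frac12$, we apply Lemma \ref{Mor} with $n=0$ and $\gamma=\frac14$. We take $\zeta$ equal to $1$ on $\fB$, and supported where $x>0$ and $\ell\gtrsim\ell_0$. By \eqref{err},
\[
\ell_0^{-1}\int_\fB|\nabla w|^2\les\sum_{\ell\gtrsim\ell_0\text{ dyadic}}(\ell/\ell_0)^{1/2}\ell^{-1+\e}(N\ell)^{2-2s-\delta}\les\ell_0^{-1+\e}(N\ell_0)^{2-2s-\delta}.
\]
All the integrals converge absolutely, so compact support is not needed.

Now let $x_0\le-\frac12$. In a cell, $\psi$ differs in $L^2$ from a constant by $O_B(\|(D\psi,F)\|_{L^2})$. So \eqref{base} gives $\|w\|_{H^1}\les V^{1/4}+N^{-\infty}$ on blocks with $x\le0$. Choose $C_1$ so that this is $O(N^{-s-1})$ for $x\le2-C_1\log N$, which proves \eqref{gain} there. For the other blocks, we cut off $w$ at $x=-C_1\log N$ and apply Lemma \ref{Mor} with $\zeta=-1$ on $\fB$ and $\zeta=0$ for $x>0$. We take $n=0$, and $\gamma$ so small that $V^{-\gamma}\les N^{\delta/4}$ on the support. There are $O(\log N)$ unit intervals in $x$, so \eqref{err} gives $\int_\fB|\nabla w|^2\les N^{2-2s-\delta/2}$.

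For $|x_0|\le\frac12$ we use Lemma \ref{trap}, in which we now know that $\mathcal O\les N^{-\delta/4+\e}$.
\end{proof}

Thus limit solutions are smooth. Undoing the scaling, we have for $x\ge0$ and all $k\ge0$
\begin{equation}\label{far}
|D^k\psi|\les\ell^{\e-k},\qquad|\nabla^kF|\les\ell^{\e-2-k}.
\end{equation}
For $x\le0$, interpolation with \eqref{base} and Sobolev's inequality in each cell give
\begin{equation}\label{near}
\big\||D^{k+1}\psi|+V^{-1/2}|\nabla^kF|\big\|_{L^2(\fB)}\les V^{1/2-\e},\qquad
V^{1/2}|D^{k+1}\psi|+|\nabla^kF|\les V^{1/2-\e},\qquad V^{1/2}|\psi|\les V^{1/4-\e}.
\end{equation}
The last bound uses $\|\psi\|_\infty\les\|\psi\|_2+\|\psi\|_2^{1/2}\|\sD\psi\|_\infty^{1/2}$ on $S^2$.

\section{Commutator Estimates and Analyticity}
\begin{Proposition}\label{analytic}
Every limit solution is real analytic, in a suitable gauge near each point.
\end{Proposition}

\subsection{The Commuted Equation}
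We work in the temporal gauge, and let $\nabla=D\oplus\nabla^h$, so that $|\cR|\les\ell^{-1}$. In this section we set
\[
w_0=(\psi,0),\qquad w_k=(\partial_t^k\psi,V^{-1/2}\partial_t^kA)\quad(k\ge1),\qquad S_k=\cP w_k .
\]
We differentiate the equation for $\psi$, and use the Gauss law $\dv_h\partial_tA=VJ_t$ to remove derivatives of $\partial_t^iA$. We also differentiate the wave equation for the electric field $\partial_tA$, whose source is $i_{\partial_t}d(VJ)$. With a constant independent of $k$, the result is
\begin{equation}\label{Sk}
|S_k|\les\ell^{-2}|w_k|+\sum_{i=1}^k\binom kiV^{1/2}|w_i|\big(|\nabla w_{k-i}|+\ell^{-1}|w_{k-i}|\big)+\sum_{i_1+i_2+i_3=k}\frac{k!\,V|w_{i_1}||w_{i_2}||w_{i_3}|}{i_1!\,i_2!\,i_3!}.
\end{equation}

In Lemma \ref{Mor} take $\zeta=\tanh x$, $n=3$ and $\gamma=\frac14$. Let $\|v\|^2=\sup_{t_0}\int\ell^{-1}\varpi|v|^2$, and define
\[
n_k=\|w_k\|,\qquad d_k=\|\nabla w_k\|,\qquad\cN_k=\|\nabla_xw_k\|+\|\zeta\nabla w_k\|.
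\]
For $k\ge3$ these and $\|\ell S_k\|$ are finite, by \eqref{far} and \eqref{near}. For $k\ge1$, let $b_k$ be the supremum of $\ell\|V^{1/2}w_k(t)\|_{H^2}$ over times and unit balls of $h$. It is also finite. With constants independent of $k$,
\begin{subequations}
\begin{align}
\cN_k^2&\les n_k^2+\|\zeta\ell S_k\|^2+n_k\|\ell S_k\|,\label{a1}\\
\|\zeta w_k\|&\le\cN_{k-1},\qquad n_k^2\les\cN_{k-1}(\cN_k+\cN_{k-1}),\label{a2}\\
d_k&\les n_{k+1}+n_k+\|\ell S_k\|,\label{a3}\\
b_k&\les n_k+\dots+n_{k+3}+\|\ell S_k\|+\|\ell S_{k+1}\|.\label{a4}
\end{align}
\end{subequations}
Here \eqref{a1} is Lemma \ref{Mor}. For \eqref{a2}, use $w_k=\nabla_tw_{k-1}$, write $1=\zeta'+\zeta^2$ and integrate by parts. The bound \eqref{a3} is \eqref{idL}. For \eqref{a4}, use interior elliptic regularity for $\cP+\nabla_t^2$, Sobolev's inequality in $t$, and the bound $\ell^{-1}\varpi\gtrsim\ell^2$ for $|t-t_0|\le1$.

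Trapping costs half a derivative in $d_k$, and \eqref{a2} gains half a derivative in $n_k$. These two effects will cancel in the last term of \eqref{a1}.

\subsection{The Induction}
Let
\[
\alpha_k=\alpha_0H^{(k-8)_+}\frac{k!}{(k+1)^8},\qquad\hat\alpha_k=(\alpha_k\alpha_{k+1})^{1/2}.
\]
We prove that, for suitable $\alpha_0$ and $H\ge1$,
\begin{equation}\label{ind}
\cN_k\le\alpha_k,\qquad\|\ell S_k\|\le\hat\alpha_k\qquad(k\ge3).
\end{equation}
Fix $\alpha_0$ so that this holds for $k\le8$. The constants below may depend on $\alpha_0$, but not on $H$ or $k$.

Let $k\ge9$, assume \eqref{ind} at lower orders, and put $\varkappa=\max(1,\cN_k/\alpha_k)$. By \eqref{a2}--\eqref{a4},
\[
n_i\les\hat\alpha_{i-1},\quad d_i\les\varkappa\hat\alpha_i\quad(3\le i<k),\qquad n_k\les\varkappa\hat\alpha_{k-1},\qquad b_i\les\alpha_{i+3}\quad(1\le i\le k/2).
\]
We have $V^{1/2}(|\nabla w_0|+\ell^{-1}|w_0|)\les\ell^{-1}$ and $V^{1/2}|w_0|\les\ell^{-1/2}$. So the terms of \eqref{Sk} which contain $w_k$ are $O(\ell^{-1}|w_k|)$.

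In the other quadratic terms we use Sobolev's inequality on unit balls. We put the factor of lower index $i$ in $H^2$, and the other factor, together with $\zeta$ if it is present, in $H^1$. In the other cubic terms we put the two factors of lower index in $L^\infty$. For $1\le i\le k/2$, and for $i_1\le i_2\le i_3<k$ with sum $k$, the definition of $\alpha_k$ gives
\[
\binom ki\alpha_{i+3}\alpha_{k-i}\les\frac{\alpha_k}{H(1+i)^5},\qquad
\frac{k!\,\alpha_{i_1+3}\alpha_{i_2+3}\alpha_{i_3}}{i_1!\,i_2!\,i_3!}\les\frac{\alpha_k}{H(1+i_1)^5(1+i_2)^5}.
\]
The same holds with $\alpha_{k-i}$, $\alpha_{i_3}$ and $\alpha_k$ replaced by their hatted versions. Summing,
\[
\|\zeta\ell S_k\|\les H^{-1}\alpha_k,\qquad\|\ell S_k\|\les\varkappa H^{-1}\hat\alpha_k .
\]
Since $\hat\alpha_{k-1}^2\les H^{-1}\alpha_k^2$ and $\hat\alpha_{k-1}\hat\alpha_k\les\alpha_k^2$, \eqref{a1} gives $\cN_k^2\les H^{-1}\varkappa^2\alpha_k^2$. For large $H$ this forces $\varkappa=1$, and \eqref{ind} follows.

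\begin{proof}[Proof of Proposition \ref{analytic}]
By \eqref{ind}, $b_k\le C^{k+1}k!$. So on a spatial ball, $A$, $\Re\psi$ and $\Im\psi$ extend to $H^2$-valued holomorphic functions of $t+it'$. We pass to the Coulomb gauge on the ball by solving a Dirichlet problem at each time, which preserves this property. The system is then semilinear with analytic coefficients. Its principal part is triangular, with $\Delta_h$ or $\Delta_h-\partial_t^2$ on the diagonal. On holomorphic functions we may add $2(\partial_t^2+\partial_{t'}^2)$ to each diagonal entry, and the system becomes elliptic in the five real variables. Its solutions are smooth by the usual bootstrap. Smooth solutions of analytic elliptic systems are analytic \cite{Mo}.
\end{proof}

\section{Unique Continuation from the Horizon}
\begin{Proposition}\label{stat}
For a limit solution there is a time independent real function $\cA$, tending to zero uniformly as $x\to-\infty$, such that $i_{\partial_t}F=-d\cA$ and $D_t\psi=i\cA\psi$.
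\end{Proposition}

Let $m=(1+t^2/L^2)^{-1}$ and $\|z\|_\lambda=\|e^{-\lambda x}mz\|_{L^2(x\le-X)}$, with $L$ and $X$ large. We say that $z$ has \emph{rate} $\lambda$ if this norm is finite. Recall that $V^{1/2}\approx e^{\kappa x}$.

\begin{Lemma}\label{Carl}
Let $\nabla$ be $D$ or the trivial connection, and let $\lambda\ge\kappa/5$. Suppose that $z\in H^2_{loc}$ is supported in $x\le-X$, that $z$ and $\nabla z$ have rate $\kappa/5$, and that $\cP z$ has rate $\lambda$. Then $\|z\|_\lambda+\|\nabla z\|_\lambda\le C\|\cP z\|_\lambda$, with $C$ independent of $\lambda$ and $X$.
\end{Lemma}
\begin{proof}
First let $z$ have compact support, and put $v=e^{-\lambda x}z$. Then $e^{-\lambda x}\cP z=(\cP+\lambda^2)v+2\lambda\nabla_xv$, and
\[
\|e^{-\lambda x}\cP z\|^2_{L^2}=\|(\cP+\lambda^2)v\|_{L^2}^2+4\lambda^2\|\nabla_xv\|^2_{L^2}+2\lambda\int V'|\sn v|^2+O\Big(\lambda\int|F||v||\nabla v|\Big).
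\]
Here $V'\approx V$, and $|F|$ is small by \eqref{near}. Pairing $(\cP+\lambda^2)v$ with $v$ controls $\nabla_tv$ and $\lambda v$. We obtain
\[
\lambda^3\|v\|_{L^2}^2+\lambda\|\nabla v\|_{L^2}^2\les\|e^{-\lambda x}\cP z\|^2_{L^2}.
\]
Now apply this to $m_1z$, where $m_1(t,x)>0$ and $|\partial m_1|+|\partial^2m_1|\le\e_0m_1$. The commutator is absorbed for a fixed small $\e_0$. By cutting off, the resulting estimate holds whenever both sides are finite. Taking $m_1=m/(e^{\e_1x}+\tau)$ with a fixed small $\e_1$, and letting $\tau\to0$, raises the known rate of $z$ and $\nabla z$ by $\e_1$. After finitely many such steps we reach $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stat}]
A dot denotes $\partial_t$. By \eqref{FI} and \eqref{near}, the quantities $J$, $\nabla J$, $\cP\dot\rho$ and $\cP\dot\sigma$ are $O(V^{1/5})$ in $L^2$ on blocks, so they have rate $\kappa/5$. By \eqref{Max1}, the projections of $\dot\rho,\dot\sigma$ onto finitely many spherical harmonics have this rate, and so do their gradients. We apply Lemma \ref{Carl} to these projections, after a cutoff, and pass to the limit. Thus $\dot\rho$, $\dot\sigma$ and their gradients have rate $\kappa/5$.

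Define
\[
\cA=-\int_{-\infty}^xV\rho\,dx',\qquad a=i_{\partial_t}F+d\cA,\qquad\Psi=D_t\psi-i\cA\psi .
\]
Then $a_x=0$ and $da=\dot F$. Write $\slashed a$ for the angular part of $a$. By \eqref{Max},
\begin{equation}\label{transp}
\begin{gathered}
\partial_xa_t=-V\dot\rho,\qquad\partial_x\slashed a=\dot F_{x\cdot},\qquad\partial_x\dv\slashed a=\dot J_x-\partial_t\dot\rho,\\
\big|(\partial_t\mp\partial_x)(\dot F_{t\cdot}\pm\dot F_{x\cdot})\big|\les V^{1/2}\big(|\nabla\dot\rho|+|\nabla\dot\sigma|+|\dot J|\big).
\end{gathered}
\end{equation}
Each transported quantity tends to zero as $x\to-\infty$, at least in each spherical harmonic. Set
\begin{align*}
Y&=|\dot F_{t\cdot}|+|\dot F_{x\cdot}|+|\slashed a|+V^{-1/2}(|a_t|+|\partial_ta_t|)+V^{1/2}|\dv\slashed a|,\\
Z_1&=V^{1/2}\big(|\dot\rho|+|\nabla\dot\rho|+|\dot\sigma|+|\nabla\dot\sigma|\big),\qquad Z=Z_1+|\Psi|+|D\Psi|.
\end{align*}
Integrating \eqref{transp} from $x=-\infty$ and using Young's inequality, we get, uniformly for $\lambda\ge6\kappa/5$,
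\begin{equation}\label{Yest}
\|Y\|_\lambda\les\|Z_1\|_\lambda+\|V^{1/2}\dot J\|_\lambda .
\end{equation}
In particular $Y$ and $Z_1$ have rate $6\kappa/5$. The bound on $\dv\slashed a$ shows that $\cA$ and $\Psi$ are in $H^2_{loc}$. Together with \eqref{near}, \eqref{Yest} also shows that $\Psi$ and $D\Psi$ have rate $\kappa/5$.

The pair $(a,\Psi)$ is the time derivative of the solution in the gauge $A_t=\cA$, $A_x=0$. Explicitly,
\[
(D_t-i\cA)D\psi=D\Psi+ia\psi,\qquad(\cP-VW)\Psi=-2ia\cdot D\psi-i(V\dv\slashed a-\partial_ta_t)\psi .
\]
We use the first identity to differentiate $J$ and \eqref{FI}. Then the pointwise bounds in \eqref{near} give
\begin{equation}\label{closed}
|\cP\Psi|+V^{1/2}\big(|\cP\dot\rho|+|\cP\dot\sigma|+|\dot J|\big)\les V^{1/5}(Y+Z).
\end{equation}
Cut off in $-X-1\le x\le-X$, and apply Lemma \ref{Carl} to $\Psi$ with parameter $\lambda$, and to $\dot\rho,\dot\sigma$ with parameter $\lambda-\kappa$. With \eqref{Yest} and \eqref{closed}, this gives
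\[
\|Y+Z\|_\lambda\le C\|V^{1/5}(Y+Z)\|_\lambda+C_Xe^{\lambda(X+1)},\qquad\lambda\ge6\kappa/5,
\]
whenever the right side is finite. By iteration, $Y+Z$ has every rate. For large $X$ we absorb the first term on the right. Letting $\lambda\to\infty$ shows that $a=0$ and $\Psi=0$ for $x<-X-1$.

In that region $\dot F=da=0$, so $\dot F=0$ everywhere by Proposition \ref{analytic}. Hence $i_{\partial_t}F$ is closed, and $\cA$ extends from that region to an analytic primitive of $-i_{\partial_t}F$, which is time independent. The analytic section $D_t\psi-i\cA\psi$ vanishes on an open set, and therefore everywhere.
\end{proof}

\section{Proof of the Main Theorem}
\subsection{The Stationary Solutions}
\begin{Proposition}\label{nohair}
Every limit solution has $\psi=0$ and $F=F^q$ for some $q$.
\end{Proposition}
\begin{proof}
By Proposition \ref{stat},
\begin{equation}\label{ell}
\Delta_h\cA=V|\psi|^2\cA,\qquad D_x^2\psi+V\sD^2\psi+P\psi=0,\qquad P=\cA^2-VW .
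\end{equation}
By \eqref{far}, $|d\cA|\les x^{\e-2}$, so $\cA$ tends to a constant $\cA_\infty$ as $x\to\infty$.

If $\cA_\infty=0$, the maximum principle gives $\cA=0$. Then $\int_{S^2}|\psi|^2$ is a convex function of $x$. By \eqref{base} it grows sublinearly at both ends, so it is constant. Since $W>0$, this forces $\psi=0$.

If $\cA_\infty\ne0$, then $|\cA|^k|\psi|=|D_t^k\psi|\les x^{\e-k}$ for every $k$. So $\psi$, and by interpolation $D\psi$, decay faster than any power. We now use the method of Kato \cite{Ka}. Let $v=x^\lambda\psi$ and
\[
G(x)=\int_{S^2}|D_xv|^2+\big(P+\lambda(\lambda+1)x^{-2}\big)|v|^2-V|\sD v|^2 .
\]
By \eqref{ell} and \eqref{far},
\[
(x^2G)'=\int_{S^2}(4\lambda+2)x|D_xv|^2+x(2P+xP_x)|v|^2-(x^2V)'|\sD v|^2+O\big(x^\e|v|V^{1/2}|\sD v|\big).
\]
For large $x$ we have $2P+xP_x\ge\cA_\infty^2$. We also have $-(x^2V)'\ge V$, because $x=r+2M\log r+O(1)$ with $M>0$. So $(x^2G)'\ge0$ for $x\ge X$, with $X$ independent of $\lambda\geq0$. Since $x^2G\to0$ at infinity, $G\le0$ for $x\ge X$. On the other hand, $G(x)>0$ for large $\lambda$ unless $\psi(x,\cdot)=0$. Thus $\psi$ vanishes for $x\ge X$, and everywhere by analyticity.

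Now $J=0$. By \eqref{FI}, each spherical harmonic coefficient $y$ of $\rho$ or $\sigma$ of degree $n$ solves $y''=n(n+1)Vy$. It is bounded as $x\to-\infty$ by \eqref{Max1} and \eqref{near}, and it is $O(x^\e)$ as $x\to\infty$. Since $y^2$ is convex, $y$ is constant, and is zero unless $n=0$. Finally, \eqref{Max1} shows that $F_{t\cdot}$ and $F_{x\cdot}$ are harmonic one-forms on $S^2$, so they vanish.
\end{proof}

\subsection{Convergence}\label{final}
We return to the solution of Theorem \ref{Main}, which is global by Lemma \ref{global} below. By Propositions \ref{compact} and \ref{nohair}, every sequence $t_n\to\infty$ has a subsequence along which $(\psi,D\psi,F)(\cdot+t_n)\to(0,0,F^q)$ in $L^2_{loc}$ of spacetime, for some $q$.

This convergence also holds on the slices $t=t_n$. Indeed, for a cutoff $\chi(x)$ the function $\int\chi e\,dx$ is Lipschitz in $t$ by \eqref{cons}. So its value at $t_n$ tends to the corresponding energy of $F^q$. Also $\partial_tF$ is bounded in distributions by \eqref{Max}, so $F(t_n)\rightharpoonup F^q$. Weak convergence together with convergence of the energy gives \eqref{conv} along $t_n$.

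It remains to show that $q$ does not depend on the sequence. The energy of $F^q$ is $\mathcal E(q)=4\pi(q^2+\sigma_0^2)\int V\,dx$. Let $q_1$ and $q_2$ arise from two sequences. By Lemma \ref{tight} and conservation of energy, for $t_2\ge t_1$,
\[
\int\big(e-K^{-1}f_K(t_2-t_1,x)j\big)(t_2)\,dx\le\int\big(e-K^{-1}f_K(0,x)j\big)(t_1)\,dx+\frac CK .
\]
The integrand on the left is nonnegative, and $j=0$ for a Coulomb field. So the lower limit of the left side along the second sequence is at least $\mathcal E(q_2)$. On the right, $K^{-1}f_K(0,x)=\sgn x$ for large $|x|$. By Lemma \ref{incoming}, that integral tends to $\mathcal E(q_1)$ along the first sequence. Letting $K\to\infty$ gives $q_2^2\le q_1^2$, and by symmetry $q_1^2=q_2^2$.

The mean of $\rho$ over $\{|x|\le1\}\times S^2$ is a bounded continuous function of $t$, and its limit points are the possible values of $q$. There are at most two of them, so it converges. This completes the proof of Theorem \ref{Main}.\qed

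\section{Appendix: The Null Form Estimate and Global Existence}
\begin{proof}[Proof of Lemma \ref{null}]
Normalize $\|u_i\|_{X^0}=1$. By antisymmetry we may assume that $u_0$ has the lowest frequency, so that $u_1$ and $u_2$ have frequency about $\lambda$. By \eqref{Str} we may assume that $\lambda_0$ is large. Let $\theta=\lambda_0^{-c}$ with $c$ small.

Take an even homogeneous partition of unity $\chi_\Gamma(\xi)$ on $\R^4$, adapted to double cones $\Gamma$ of aperture $\theta$. Let $\tilde\chi_\Gamma$ be a similar cutoff which equals $1$ within angle $\theta$ of the support of $\chi_\Gamma$. We split $\cQ(u_0,u_1)$ into $\sum_\Gamma\cQ(\chi_\Gamma(D)u_0,\tilde\chi_\Gamma(D)u_1)$ and a remainder.

\emph{Small angles.} In the term indexed by $\Gamma$, only frequencies of $u_2$ within angle $O(\theta)$ of $\Gamma$ contribute. In coordinates adapted to $\Gamma$, each product in $\cQ$ contains a derivative transverse to the axis. So the sum is bounded by finitely many terms
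\[
\theta\lambda_0\lambda\int\sup_\Gamma\|m_\Gamma u_0(t)\|_{L^\infty}\Big(\sum_\Gamma\|m'_\Gamma u_1(t)\|_{L^2}^2\Big)^{1/2}\Big(\sum_\Gamma\|m''_\Gamma u_2(t)\|^2_{L^2}\Big)^{1/2}dt,
\]
where the multipliers are normalized bump functions adapted to the corresponding dyadic sectors. The first factor is dominated by the maximal function in time of $\|u_0\|_{L^\infty_x}$, so it is $O(\lambda_0^{1+\e})$ in $L^2_t$. The third is $O(1)$ in $L^2_t$ by Plancherel's theorem.

For the second, fix the spatial frequency, and let $k(t)$ be the $\ell^2$-valued kernel in time of $(m'_\Gamma)_\Gamma$. Bounded overlap and Plancherel's theorem give $\int|k|^2\la\theta\lambda t\ra^2dt\les\lambda$. By Cauchy--Schwarz, the second factor is $O(\theta^{-1/2}\|u_1\|_{L^\infty L^2})$ at every time. The total is $O(\theta^{1/2}\lambda_0^{2+\e}\lambda)$.

\emph{Large angles.} Let $\hat\xi=\xi/\lambda_0$ and $\hat\eta=\eta/\lambda$ be the normalized frequencies of $u_0$ and $u_1$. On the support of the remainder, the lines through them make an angle at least $\theta$. Let $g_y$ be the Lorentzian bilinear form associated with $\Box$ at $y$, and put
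\[
p_1=g_y(\hat\xi,\hat\xi),\qquad p_2=g_y(\hat\eta,\hat\eta),\qquad p_3=g_y(\hat\xi,\hat\eta).
\]
A Lorentzian form does not vanish identically on any plane, so $\sum p_i^2\gtrsim\theta^4$. Hence the symbol of the remainder is $\lambda_0\lambda\sum m_i(y,\hat\xi,\hat\eta)p_i$, where each derivative of $m_i$ is bounded by a power of $\theta^{-1}$.

We expand $m_i$ in a Fourier series in $(\hat\xi,\hat\eta)$. The resulting multipliers act on $X^0$ with norms growing polynomially in the index. So, at the cost of a factor $\theta^{-C}$, it suffices to bound the following expressions, in which $c(y)$ is bounded in $C^2$:
\[
\frac\lambda{\lambda_0}\int c\,\Box u_0\,u_1u_2,\qquad\frac{\lambda_0}\lambda\int c\,u_0\,\Box u_1\,u_2,\qquad\int c\,g_y(\partial u_0,\partial u_1)u_2 .
\]
In the third we write $2g_y(\partial u_0,\partial u_1)=\Box(u_0u_1)-u_0\Box u_1-u_1\Box u_0$ and integrate by parts. We have
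\[
\|\Box u_0\|_{L^2L^\infty}\les\lambda_0^{5/2},\qquad\|u_0\|_{L^2L^\infty}\les\lambda_0^{1+\e},\qquad\|\Box u_1\|_{L^2}+\|\Box^*(cu_2)\|_{L^2}\les\lambda,
\]
and $u_1,u_2$ are bounded in $L^2\cap L^\infty L^2$. So all three expressions are $O(\lambda_0^{3/2}\lambda)$. The large angles therefore contribute $O(\theta^{-C}\lambda_0^{3/2}\lambda)$, and we choose $c$ small.
\end{proof}

The next statement is the analogue for \eqref{MKG} of the theorems of \cite{EM} and of Chru\'sciel and Shatah \cite{CS}. We include a proof, which uses only \eqref{ids} and Section 3.

\begin{Lemma}\label{global}
Smooth data satisfying the Gauss constraint have a smooth solution on the whole exterior.
\end{Lemma}
\begin{proof}
By finite speed of propagation we may assume that the data for $\psi$ have compact support: cut them off, and recompute $\rho$ from the first equation in \eqref{Max1}. Outside a spatially compact set the solution is then a linear Maxwell field. Suppose the solution is smooth for $0\le t<T$. It suffices to extend it near each point of $\{t=T\}$.

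Let $d$ be the $h$-distance to such a point. Cover $\{d\le6(T-t),\ t_1\le t<T\}$, with $t_1$ close to $T$, by a grid in which $l$ is a small multiple of $T-t$. There are boundedly many cells of each dyadic size. The energy and Sobolev inequalities give $B_Q\les l^{1/2}$.

We pair $\cP w_N$ with $\theta(t)\Theta(d/(T-t))\nabla_tw_N$ as in \eqref{idE}, where $\Theta$ decreases from $1$ to $0$ on $[4,5]$. The function $\Theta(d/(T-t))$ is nonincreasing along causal curves, so its derivatives contribute with a favourable sign. Near $t_1$ the solution is smooth, and the energy of $w_N$ is $O(N^{-2})$. Summing \eqref{err} over dyadic sizes gives
\[
\|\nabla w_N\|^2_{L^2(Q)}\les l\,(Nl)^{-\delta/2}
\]
for cells in $\{d\le4(T-t)\}$ with $Nl$ large. By \eqref{recover} and \eqref{upgrade}, there is $s>1$ such that $c_Q(s)\les l^{1/2}$ in $\{d\le3(T-t)\}$.

Now rescale by $\tau=T-t$. Use the gauge of Section 3 on a thin smooth convex neighbourhood of the ball $\{d\le2\tau\}$ at time $T-\tau$. The transition functions are smooth, so the rescaled Cauchy data on this ball are $O(\tau^{1/2})$ in $H^{s'}\times H^{s'-1}$ for $1<s'<s$. We change $\partial_0a_0$ to satisfy the Lorenz condition. In the Lorenz gauge the system has the form $\Box u=u\,\partial u+u^2+u^3$ plus linear terms. By the Strichartz estimates, as in \cite{PS}, small data in this space give a solution on any fixed time interval, and smoothness persists. For small $\tau$ this extends the solution past the given point. The argument for negative times is the same.
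\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} H. Bahouri and J.-Y. Chemin, \'Equations d'ondes quasilin\'eaires et estimations de Strichartz, Amer. J. Math. 121 (1999).
\bibitem{B} P. Blue, Decay of the Maxwell field on the Schwarzschild manifold, J. Hyperbolic Differ. Equ. 5 (2008).
\bibitem{CS} P. Chru\'sciel and J. Shatah, Global existence of solutions of the Yang-Mills equations on globally hyperbolic four dimensional Lorentzian manifolds, Asian J. Math. 1 (1997).
\bibitem{DR} M. Dafermos and I. Rodnianski, A new physical-space approach to decay for the wave equation with applications to black hole spacetimes, arXiv:0910.4957.
\bibitem{DLZ} B. Dehman, G. Lebeau and E. Zuazua, Stabilization and control for the subcritical semilinear wave equation, Ann. Sci. \'Ec. Norm. Sup\'er. 36 (2003).
\bibitem{Dy} S. Dyatlov, Spectral gaps for normally hyperbolic trapping, Ann. Inst. Fourier 66 (2016).
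\bibitem{EM} D. Eardley and V. Moncrief, The global existence of Yang-Mills-Higgs fields in 4-dimensional Minkowski space I, II, Comm. Math. Phys. 83 (1982).
\bibitem{G} D. Gajic, Charged scalar fields on Reissner--Nordstr\"om spacetimes I: integrated energy estimates, arXiv:2603.28874.
\bibitem{GMA} B. E. Gunara, Mulyanto and F. T. Akbar, Coulomb sectors and scattering for Maxwell-Higgs fields on Schwarzschild and slowly rotating Kerr backgrounds, arXiv:2603.04202.
\bibitem{HR} J. Hale and G. Raugel, Regularity, determining modes and Galerkin methods, J. Math. Pures Appl. 82 (2003).
\bibitem{HK} G. Holzegel and C. Kauffman, A note on the wave equation on black hole spacetimes with small non-decaying first order terms, arXiv:2005.13644.
\bibitem{IK} A. Ionescu and S. Klainerman, On the uniqueness of smooth, stationary black holes in vacuum, Invent. Math. 175 (2009).
\bibitem{JL} R. Joly and C. Laurent, Stabilization for the semilinear wave equation with geometric control condition, Anal. PDE 6 (2013).
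\bibitem{JL2} R. Joly and C. Laurent, Decay of semilinear damped wave equations: cases without geometric control condition, arXiv:1901.06169.
\bibitem{Kap} L. Kapitanski, Some generalizations of the Strichartz-Brenner inequality, Leningrad Math. J. 1 (1990).
\bibitem{Ka} T. Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient, Comm. Pure Appl. Math. 12 (1959).
\bibitem{K} C. Kauffman, Global stability for charged scalar fields in an asymptotically flat metric in harmonic gauge, arXiv preprint (2018).
\bibitem{KL} C. Kauffman and H. Lindblad, Global stability of Minkowski space for the Einstein-Maxwell-Klein-Gordon system in generalized wave coordinates, Ann. Henri Poincar\'e 24 (2023).
\bibitem{KM} S. Klainerman and M. Machedon, On the Maxwell-Klein-Gordon equation with finite energy, Duke Math. J. 74 (1994).
\bibitem{LS} H. Lindblad and J. Sterbenz, Global stability for charged-scalar fields on Minkowski space, Int. Math. Res. Pap. (2006).
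\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. Sogge, Local smoothing of Fourier integral operators and Carleson-Sj\"olin estimates, J. Amer. Math. Soc. 6 (1993).
\bibitem{Mo} C. B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, Amer. J. Math. 80 (1958).
\bibitem{PS} G. Ponce and T. Sideris, Local regularity of nonlinear wave equations in three space dimensions, Comm. Partial Differential Equations 18 (1993).
\bibitem{ST} J. Sterbenz and D. Tataru, Local energy decay for Maxwell fields part I: spherically symmetric black-hole backgrounds, Int. Math. Res. Not. (2015).
\bibitem{VdM} M. Van de Moortel, Decay of weakly charged solutions for the spherically symmetric Maxwell-charged-scalar-field equations on a Reissner--Nordstr\"om exterior space-time, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{YY} S. Yang and P. Yu, On global dynamics of the Maxwell-Klein-Gordon equations, Camb. J. Math. 7 (2019).
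\end{thebibliography}
\end{document}
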